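\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\U}{\mathcal U}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\End}{\operatorname{End}}
\newcommand{\hol}{\operatorname{hol}}

\title{A simple nuclear C$^*$-algebra whose unitary components contain a free group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a simple, separable, unital, nuclear C$^*$-algebra $A$ with a unique tracial state such that $K_1(A)=0$, while $\U(A)/\U_0(A)$ contains a nonabelian free group. It follows that $A$ is stably finite but not approximately subhomogeneous, nor even an inductive limit of type~I algebras. The free group is detected by the holonomy of a flat unipotent connection whose entries are integrals of Euler forms. We also prove that every countable abelian group is isomorphic to $\U(A)/\U_0(A)$ for some simple unital ASH algebra with $K_1(A)=0$, and that an AH algebra can be used exactly when the group is torsion.
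\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a unital C$^*$-algebra, and write $\pi_0\U(A)=\U(A)/\U_0(A)$ for the group of components of its unitary group. Stabilization defines
\[
 \kappa_A:\pi_0\U(A)\longrightarrow K_1(A),
\]
and $A$ is called \emph{$K_1$-injective} when $\kappa_A$ has trivial kernel. For non-simple algebras it has long been known that $\pi_0\U(A)$ need not even be abelian \cite{Yuen}.

The kernel is trivial for algebras of stable rank one \cite{Rieffel}, for purely infinite simple algebras \cite{Cuntz}, and for $\mathcal Z$-stable algebras \cite{Jiang}; see \cite{EHSSTW} for recent results on pure algebras. Villadsen found a simple algebra for which $\kappa_A$ is not surjective \cite{Vil02}. The first simple algebra for which it is not injective is due to Toms \cite{Toms26}: it is an AH algebra with $K_1(A)=0$ such that $\pi_0\U(A)$ has an element of order two. Since then, Ravnanger, R{\o}rdam and Toyota have shown that proper infiniteness does not imply $K_1$-injectivity, without a claim of simplicity \cite{RRT}. These results do not say how large the kernel can be for a simple algebra, or which groups occur. We address both questions.

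\begin{theorem}\label{thm:free}
There is a simple, separable, unital, nuclear C$^*$-algebra $A$, satisfying the UCT and having a unique tracial state, such that
\[
 K_1(A)=0\qquad\text{and}\qquad \pi_0\U(A)\ \text{contains the free group }\F_2.
\]
\end{theorem}

Unlike the example in \cite{Toms26}, this algebra cannot be AH. In fact much more is true.

\begin{corollary}\label{cor:notASH}
The algebra of Theorem~\ref{thm:free} is simple, separable, nuclear and stably finite, but it is not an inductive limit of type~I C$^*$-algebras. In particular, it is not approximately subhomogeneous (ASH).
\end{corollary}

This gives a negative answer to the question whether every simple, stably finite, nuclear C$^*$-algebra is ASH. The absence of a counterexample is noted in \cite{Toms11}, and the question is stated as open in the introduction of \cite{EHSSTW}.

For abelian groups we can prescribe $\pi_0\U(A)$ exactly.

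\begin{theorem}\label{thm:abelian}
Let $G$ be a countable abelian group.
\begin{enumerate}
\item[(i)] There is a simple, separable, unital, infinite-dimensional ASH algebra $A$ with a unique tracial state such that $K_1(A)=0$ and $\pi_0\U(A)\cong G$.
\item[(ii)] Such an $A$ can be chosen to be AH if and only if $G$ is a torsion group. In that case it can also be chosen to have stable rank at most two.
\end{enumerate}
\end{theorem}

The case $G=\Z/2$ of (ii) contains the main theorem of \cite{Toms26}. The bound on the stable rank is optimal whenever $G\ne0$, by \cite{Rieffel}.

We now outline the proof of Theorem~\ref{thm:free}. Consider a finite chain of overlapping copies of $SU(2)$ inside a unitary group, with an angle controlling each overlap. Let $x$ be the product of the even-numbered copies and $y$ the product of the odd-numbered ones. When an angle is $0$, the chain breaks into two shorter chains. When it is $\pi/2$, there is a common fixed vector. Integrating an Euler form over the parameter space of each chain, we find that these two boundary conditions turn Stokes' theorem into the flatness equation for a strictly upper triangular matrix of one-forms. The resulting holonomy separates all words in $x$ and $y$. Since only neighbouring sites interact, $x$ and $y$ lie in a nuclear algebra. We then add twisted point evaluations to obtain simplicity, and use a dimension drop algebra to remove $K_1$.

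Several ingredients have earlier sources. Twisted point evaluations are due to Villadsen \cite{Vil99}. Their use to protect a unitary component is due to Toms \cite{Toms26}, as is the condition $\dim X=4r$, $\langle c_r(Q)^2,[X]\rangle=1$ imposed below. For a chain of length two, our rotation is a form of the one in Bott's calculation of Samelson products \cite{Bott}. The detection of words by unipotent matrices goes back to Magnus \cite{Magnus}, and its relation to iterated integrals and Massey products to Chen \cite{Chen} and Dwyer \cite{Dwyer}. Placing an independent copy of the twisting space at every site is in the spirit of Giol and Kerr \cite{GK}.

Section~\ref{sec:prelim} collects preliminaries. Sections~\ref{sec:class} and~\ref{sec:finite} construct and compute the holonomy invariant. Section~\ref{sec:system} describes the inductive system used for all our examples. Theorem~\ref{thm:free} and Corollary~\ref{cor:notASH} are proved in Section~\ref{sec:limit}, and Theorem~\ref{thm:abelian} in Section~\ref{sec:abelian}. Lemma~\ref{lem:range} is needed only for Theorem~\ref{thm:abelian}.

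\section{Preliminaries: unstable $K_1$ and Euler classes}\label{sec:prelim}

Cohomology has integer coefficients. An AH algebra is an inductive limit of finite direct sums of algebras $\Gamma(\End E)$, where $E$ is a Hermitian vector bundle over a compact metrizable space. We abbreviate ``residually finite-dimensional'' to RFD.

We use three standard facts \cite{RLL}. The functors $\pi_0\U$ and $K_1$ commute with unital inductive limits, whether or not the connecting maps are injective. Unitaries in the identity component of a quotient lift to the identity component. Finally, if $u\in\U(A)$ and $\|s-u\|<1$, then the polar part of $s$ is a unitary of $C^*(1,s)$ homotopic to $u$ in $\U(A)$.

\subsection{The first unstable range}

For any C$^*$-algebra $B$, let $\U(B)$ be the group of unitaries $1+b$, $b\in B$, in the unitization. Let $\Phi(B)$ be the group of paths in $\U(B\otimes\K)$ which start at $1$ and end in $\U(B)$. Thus $\pi_j\Phi(B)=\pi_{j+1}(\U(B\otimes\K),\U(B))$, and there is an exact sequence
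\begin{equation}\label{eq:exact}
 K_0(B)\longrightarrow\pi_0\Phi(B)\longrightarrow\pi_0\U(B)\longrightarrow K_1(B),
\end{equation}
natural for all $*$-homomorphisms.

Let $s_j:K^0(X)\to H^{2j}(X)$ be the Newton class: it is additive and natural, and $s_j(L)=c_1(L)^j$ for a line bundle $L$. For trivial bundles, the description of $\pi_0\U$ given by the next lemma is found in \cite{HK}.

\begin{lemma}\label{lem:range}
Let $E$ be a Hermitian bundle of rank $n\ge1$ over a finite complex $X$, and put $B=\Gamma(\End E)$.
\begin{enumerate}
\item[(i)] If $j+\dim X<2n$, then $\pi_j\Phi(B)=0$.
\item[(ii)] If $\dim X\le2n$, then $\pi_0\Phi(B)\cong H^{2n}(X)$. Suppose also that $f:X'\to X$ is a map from a finite complex, that $E'=f^*E\oplus Q$ has rank $n'$, and that $\dim X'\le2n'$. Then $b\mapsto f^*b\oplus0$ induces the map $z\mapsto f^*z\cup c_{n'-n}(Q)$.
\item[(iii)] If $\dim X\le 2n$, the image of $K_0(B)$ in $H^{2n}(X)$ lies in the subgroup generated by the classes $c_{n-j}(E)s_j(\xi)$, for $0\le j\le n$ and $\xi\in K^0(X)$.
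\end{enumerate}
\end{lemma}

\begin{proof}
Trivialize the complement of the first summand in the Hilbert bundle $E^{\oplus\infty}$. Then $\U(B\otimes\K)$ is weakly equivalent to the union of the groups $U_k=\U(\Gamma(\End(E\oplus\C^k)))$. Acting on the last basis vector gives a fibration, with fiber $U_k$, from $U_{k+1}$ to the space $\Sigma_k$ of unit sections of $E\oplus\C^{k+1}$. Hence
\[
 \pi_{j+1}(U_{k+1},U_k)=\pi_{j+1}(\Sigma_k).
\]
The spheres involved have dimension $2(n+k)+1$, so this vanishes if $j+\dim X<2(n+k)$. This proves (i).

If $\dim X\le2n$, the same estimate gives $\pi_0\Phi(B)=\pi_1(\Sigma_0)$. A loop in $\Sigma_0$ is a unit section $\sigma$ of $E\oplus\C$ over $X\times S^1$. By the Hopf--Whitney theorem \cite[\S37]{Steenrod}, based loops are classified by the primary difference from the constant loop. This difference is the relative Euler class
\[
 e(E\oplus\C,\sigma)\in H^{2n+2}\bigl(X\times(D^2,S^1)\bigr)\cong H^{2n}(X).
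\]
The choice of trivial line in $E^{\oplus\infty}$ is immaterial, since any two unit sections of the complement of $E$ are homotopic. Relative Euler classes are natural, and $e(E\oplus\C\oplus Q,\sigma)=e(E\oplus\C,\sigma)\cup e(Q)$. This proves (ii).

An element of $K_0(B)$ is represented by a loop in $U_1$. The loop clutches a bundle on $X\times S^2$ with class $[E\oplus\C]+\xi\beta$, where $\xi\in K^0(X)$ and $\beta$ is the Bott element. Up to sign, the associated relative Euler class is the coefficient of $t=c_1(\beta)$ in $c_{n+1}$ of this bundle. For a line bundle $L$ we have $c(L\beta)=1+t/(1+c_1(L))$. Since $t^2=0$, the splitting principle gives $c(\xi\beta)=1+t\sum_j(-1)^js_j(\xi)$. This proves (iii).
\end{proof}

\subsection{Removing $K$-theory}

A prime dimension drop algebra is an algebra
\[
 W=Z_{p,q}=\{f\in C([0,1],M_p\otimes M_q):f(0)\in M_p\otimes1,\ f(1)\in1\otimes M_q\}
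\]
with $p,q\geq2$ coprime. The unital inclusion $\C\to W$ is a $KK$-equivalence, and $\mathcal Z$ is the closure of an increasing union of such algebras with common unit \cite{JS}. For a unital inclusion $R\subseteq D$ of separable nuclear algebras, put
\begin{equation}\label{eq:natural}
 D^\natural=\{f\in C([0,1],D\otimes W):f(0)\in D\otimes1,\ f(1)\in R\otimes W\}.
\end{equation}
This is functorial in the pair $(D,R)$. It contains $R$ as the constant functions, and $\mathrm{ev}_0:D^\natural\to D$ is the identity on $R$.

\begin{lemma}\label{lem:natural}
The algebra $D^\natural$ is separable and nuclear. It is RFD, or subhomogeneous, if $D$ is. The inclusion $R\to D^\natural$ is a $KK$-equivalence.
\end{lemma}

\begin{proof}
It is an extension of $D\oplus(R\otimes W)$ by $C_0((0,1),D\otimes W)$ and a subalgebra of $C([0,1]^2,D\otimes M_{pq})$. This gives the first two assertions. The surjection $\mathrm{ev}_1:D^\natural\to R\otimes W$ is semisplit, and its kernel is the mapping cone of the $KK$-equivalence $D\to D\otimes W$. So $\mathrm{ev}_1$ is a $KK$-equivalence. Its restriction to $R$ is the $KK$-equivalence $R\to R\otimes W$, and the last assertion follows.
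\end{proof}

\section{The unipotent holonomy class}\label{sec:class}

Fix $r\ge0$, a closed connected oriented smooth manifold $X$ of dimension $4r$, and a smooth Hermitian bundle $Q\to X$ of rank $r$. We allow $X$ to be a point. Put
\[
 E=\C\oplus Q,\qquad n=r+1,
\]
and let $e$ be the unit section spanning the first summand of $E$.

\subsection{Chains of rotations}

An \emph{interval} is a nonempty finite set of consecutive integers. Put $L=SU(2)\times X$ and $\Theta=[0,\pi/2]$. For an interval $I$, let
\[
 K_I=L\times\Theta\times L\times\dots\times\Theta\times L,
\]
with $|I|$ factors $L$ and the product orientation. The factors $L$ have coordinates $(g_k,\xi_k)$, $k\in I$. The coordinate between the factors numbered $k-1$ and $k$ is $\theta_k$. We have
\begin{equation}\label{eq:dim}
 \dim K_I=4n|I|-1.
\end{equation}
For each $k\in I$ other than $\min I$ there are two boundary faces. The \emph{cut face} $\theta_k=0$ is identified with $K_{I_{<k}}\times K_{I_{\ge k}}$, where $I_{<k}$ and $I_{\ge k}$ are the two parts of $I$. The face $\theta_k=\pi/2$ is the \emph{null face}.

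Let $\mathcal H_I$ be the Hilbert space with orthonormal basis $\{a_k,b_k:k\in I\}$. Let $v_k:\C^2\to\mathcal H_I$ be the isometry with columns
\[
 \cos\theta_k\,a_k+\sin\theta_k\,b_{k-1},\qquad b_k,
\]
where the first column is understood to be $a_k$ if $k=\min I$. The ranges of $v_k$ and $v_l$ are orthogonal when $|k-l|\ge2$. Hence
\[
 x_I=1+\sum_{k\in I\text{ even}}v_k(g_k-1)v_k^*,\qquad
 y_I=1+\sum_{k\in I\text{ odd}}v_k(g_k-1)v_k^*
\]
define unitaries $x=(x_I)$ and $y=(y_I)$ in
\[
 \Pi=\prod_I C\bigl(K_I,\mathcal B(\mathcal H_I)\bigr),
\]
the product being taken over all intervals. Embed $C(X)$ unitally in $\Pi$ by letting $f$ multiply $a_k$ and $b_k$ by $f(\xi_k)$. Note that this copy of $C(X)$ need not commute with $x$ and $y$.

For $\lambda\in\mathbb T$, let $\gamma_\lambda$ be conjugation by the unitary which multiplies $a_k$ and $b_k$ by $\lambda^k$. Since $x$ and $y$ couple only adjacent indices, we can write
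\[
 x=x^{(-1)}+x^{(0)}+x^{(1)},\qquad \gamma_\lambda(x^{(j)})=\lambda^jx^{(j)},
\]
with $x^{(j)}\in\Pi$, and likewise for $y$.

\begin{definition}
Let $D(X)\subseteq\Pi$ be the C$^*$-algebra generated by $C(X)$ and the six elements $x^{(j)},y^{(j)}$.
\end{definition}

A map $X'\to X$ induces, by pullback, a unital homomorphism $D(X)\to D(X')$. It preserves $x$ and $y$ and extends the induced map $C(X)\to C(X')$.

\begin{lemma}\label{lem:D}
The algebra $D(X)$ is separable, unital, nuclear and RFD. Each $d\in D(X)$ has the following properties.
\begin{enumerate}
\item[(i)] On the cut face $\theta_k=0$ of $K_I$, we have $d_I=d_{I_{<k}}\oplus d_{I_{\ge k}}$.
\item[(ii)] On the null face $\theta_k=\pi/2$, the line $\C a_k$ reduces $d_I$.
\end{enumerate}
Moreover, $x_I$ and $y_I$ fix $a_k$ on that null face.
\end{lemma}

\begin{proof}
Evaluations at the points of the $K_I$ separate the elements of $D(X)$, so it is RFD. The generators are eigenvectors for $\gamma$, so $\gamma$ is a point-norm continuous circle action on $D(X)$. A fixed element is block diagonal for the decomposition $\mathcal H_I=\bigoplus_k\operatorname{span}\{a_k,b_k\}$. The fixed-point algebra therefore embeds in $2\times2$ matrices over a commutative C$^*$-algebra, so it is subhomogeneous and hence nuclear. A C$^*$-algebra with a continuous compact group action is nuclear if its fixed-point algebra is nuclear \cite[Theorem~4.5.2]{BO}. Thus $D(X)$ is nuclear.

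When $\theta_k=0$, the maps $v_l$ for $l<k$ and for $l\ge k$ are those of the intervals $I_{<k}$ and $I_{\ge k}$, respectively. When $\theta_k=\pi/2$, the vector $a_k$ is orthogonal to the range of every $v_l$. This proves (i), (ii) and the last assertion for $x$ and $y$. Conditions (i) and (ii) also hold for $C(X)$, and they define a $\gamma$-invariant C$^*$-subalgebra of $\Pi$. They therefore hold on $D(X)$.
\end{proof}

Represent $E$ by a smooth projection $p=1\oplus q$ in a matrix algebra $M_N(C(X))$, and put
\[
 B(X,Q)=p\,M_N(D(X))\,p.
\]
An element $u$ of this algebra is a family of endomorphisms $u_I$ of the bundles
\[
 E_I=\bigoplus_{k\in I}\operatorname{span}\{a_k,b_k\}\otimes E_{\xi_k}\longrightarrow K_I,
 \qquad \operatorname{rank}E_I=2n|I|.
\]
These satisfy Lemma~\ref{lem:D}(i), and $a_k\otimes E_{\xi_k}$ reduces $u_I$ on the null face $\theta_k=\pi/2$. Call $u$ \emph{smooth} if every $u_I$ is smooth. The smooth elements form a dense $*$-subalgebra which contains the inverses of its invertible elements. A path is called smooth if each of its components is smooth on $[0,1]\times K_I$.

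Let $\G$ be the group of smooth invertible elements which act as the identity on $a_k\otimes E_{\xi_k}$ over every null face $\theta_k=\pi/2$. Because these subbundles are reducing, $\G$ is normalized by every smooth invertible element of $B(X,Q)$. It contains
\[
 \hat x=x\oplus q,\qquad \hat y=y\oplus q.
\]

\subsection{Admissible connections}

Fix an interval $I_0$. Let $P$ be a point, $[0,1]$, or $[0,1]^2$.

\begin{definition}
An \emph{admissible connection over $P$} is a family of connections $\nabla_I$, not necessarily unitary, on the bundles $E_I\to P\times K_I$, for intervals $I\subseteq I_0$, such that:
\begin{enumerate}
\item[(A1)] the restriction of $\nabla_I$ to $P\times\{\theta_k=0\}$ is the direct sum of the pullbacks of $\nabla_{I_{<k}}$ and $\nabla_{I_{\ge k}}$;
\item[(A2)] the section $a_k\otimes e$ is parallel for the restriction of $\nabla_I$ to $P\times\{\theta_k=\pi/2\}$.
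\end{enumerate}
\end{definition}

Both conditions are affine. They are preserved by the gauge action $u\cdot\nabla=u\nabla u^{-1}$ of $\G$, and by that of smooth paths in $\G$ when $P=[0,1]$. Fix a connection on $Q$ and use the trivial connection on $\C e$. Direct sums of their pullbacks give an admissible connection $\nabla^0$ over a point.

Let $F_I$ be the curvature of $\nabla_I$, and let
\[
 e_I=\det\Bigl(\frac{\sqrt{-1}}{2\pi}F_I\Bigr)
\]
be its Euler form. This form is closed, gauge invariant, and multiplicative under direct sums. By \eqref{eq:dim}, its degree is $\dim K_I+1$. Therefore
\[
 \omega_I=-\int_{K_I}e_I
\]
is a one-form on $P$. Our convention is $\int_K\alpha\wedge\beta=\alpha\int_K\beta$ for forms $\alpha$ on $P$ and $\beta$ on $K$. Let $\Omega$ be the strictly upper triangular matrix, indexed by $I_0\cup\{\max I_0+1\}$, whose $(\min I,\max I+1)$ entry is $\omega_I$.

\begin{lemma}\label{lem:flat}
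For every admissible connection, $d\Omega+\Omega\wedge\Omega=0$.
\end{lemma}

\begin{proof}
Since $e_I$ is closed, Stokes' theorem gives $d\omega_I=\int_{\partial K_I}e_I$. Over a null face the curvature annihilates the nowhere vanishing section $a_k\otimes e$, so $e_I$ restricts to zero there.

Consider the cut face $\theta_k=0$, and put $I'=I_{<k}$ and $I''=I_{\ge k}$. We have $K_I=K_{I'}\times\Theta\times K_{I''}$, with $\dim K_{I'}$ odd. The boundary orientation of the face is therefore the product orientation of $K_{I'}\times K_{I''}$. By (A1), $e_I$ restricts to $e_{I'}\wedge e_{I''}$. To integrate, we move a one-form on $P$ past a form of odd degree on $K_{I'}$. The face thus contributes $-\omega_{I'}\wedge\omega_{I''}$. Hence
\[
 d\omega_I=-\sum_{k\in I\setminus\{\min I\}}\omega_{I_{<k}}\wedge\omega_{I_{\ge k}},
\]
which is the stated equation.
\end{proof}

\subsection{Definition of the class}

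Let $\nabla$ and $\nabla'$ be admissible connections over a point. Choose an admissible connection over $[0,1]$ which restricts to them at $0$ and $1$; linear interpolation gives one. Solve $dY=Y\Omega$ with $Y(0)=1$, and put
\[
 \hol(\nabla,\nabla')=Y(1).
\]
This is an upper unitriangular complex matrix.

It does not depend on the choice. Indeed, linear interpolation between two choices gives an admissible connection over $[0,1]^2$. On the two sides corresponding to the endpoints, the connections are pulled back from the $K_I$. Their Euler forms vanish for degree reasons, so $\Omega=0$ on these sides. By Lemma~\ref{lem:flat}, parallel transport along the other two sides is the same.

\begin{theorem}\label{thm:nu}
The formula $\nu(u)=\hol(\nabla^0,u\cdot\nabla^0)$ defines a group homomorphism on $\G$ which is constant along smooth paths in $\G$.
\end{theorem}

\begin{proof}
Concatenating paths which are stationary near their endpoints gives
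\[
 \hol(\nabla,\nabla'')=\hol(\nabla,\nabla')\hol(\nabla',\nabla'').
\]
Gauge invariance of Euler forms gives $\hol(u\cdot\nabla,u\cdot\nabla')=\hol(\nabla,\nabla')$ for $u\in\G$. Consequently
\[
 \nu(uv)=\hol(\nabla^0,u\cdot\nabla^0)\hol(u\cdot\nabla^0,uv\cdot\nabla^0)=\nu(u)\nu(v).
\]

A smooth path $(u_t)$ in $\G$ is a gauge transformation over each $[0,1]\times K_I$. Apply it to the pullback of $\nabla^0$. The result is an admissible connection over $[0,1]$ joining $u_0\cdot\nabla^0$ to $u_1\cdot\nabla^0$. Its Euler forms equal those of the pullback of $\nabla^0$, which are zero. Thus $\hol(u_0\cdot\nabla^0,u_1\cdot\nabla^0)=1$, and $\nu(u_0)=\nu(u_1)$.
\end{proof}

\section{The finite-stage obstruction}\label{sec:finite}

We keep the notation of Section~\ref{sec:class} and now assume that
\begin{equation}\label{eq:number}
 \langle c_r(Q)^2,[X]\rangle=1.
\end{equation}
In terms of matrix units $e_{k,l}$, put
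\[
 N_x=\sum_{k\in I_0\text{ even}}e_{k,k+1},\qquad N_y=\sum_{k\in I_0\text{ odd}}e_{k,k+1}.
\]
Both matrices have square zero.

\begin{proposition}\label{prop:compute}
There is a sign $\varepsilon=\pm1$ such that $\nu(\hat x)=1+\varepsilon N_x$ and $\nu(\hat y)=1+\varepsilon N_y$.
\end{proposition}

\begin{proof}
Use the path $(1-t)\nabla^0+t\,\hat x\cdot\nabla^0$. Suppose that $I$ contains an odd integer $k$. Then neither $\hat x_I$ nor $\nabla^0_I$ depends on $g_k$. So $e_I$ is pulled back along the projection which forgets $g_k$, and $\omega_I=0$.

It remains to consider $I=\{k\}$ with $k$ even. Here $K_I=SU(2)\times X$, $E_I=\C^2\oplus Q\oplus Q$, and $\hat x_I=g\oplus1$. The Euler form is a product of two forms. One represents $c_r(Q)^2$ on $X$. The other is the second Chern form of $d+t\,g\,d(g^{-1})$ on $[0,1]\times SU(2)$. Its integral is the Chern number of the bundle on $S^4$ clutched by the identity map of $SU(2)$, which is $\pm1$.

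By \eqref{eq:number}, we obtain $\Omega=\omega N_x$ for a scalar one-form $\omega$ with integral $\varepsilon=\pm1$. Hence $\nu(\hat x)=\exp(\varepsilon N_x)=1+\varepsilon N_x$. The calculation for $\hat y$ is the same, with the parities exchanged.
\end{proof}

\begin{theorem}\label{thm:finite}
If \eqref{eq:number} holds, then the classes of $\hat x$ and $\hat y$ freely generate a free subgroup of $\pi_0\U(B(X,Q))$.
\end{theorem}

\begin{proof}
For $w\in\F_2=\langle x,y\rangle$, write $\hat w=w(\hat x,\hat y)\in\G$. We first show that if $w\ne1$, then $\nu(\hat w)\ne1$ for some $I_0$. Write
\[
 w=z_1^{l_1}\cdots z_m^{l_m},
\]
where the letters $z_j$ alternate between $x$ and $y$ and all $l_j\ne0$. Choose $I_0$ with $m$ elements, the least of which is even if $z_1=x$ and odd if $z_1=y$. By Proposition~\ref{prop:compute},
\[
 \nu(\hat w)=(1+\varepsilon l_1N_{z_1})\cdots(1+\varepsilon l_mN_{z_m}).
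\]
This matrix has size $m+1$, so only the product of all $m$ nilpotent terms contributes to its upper right entry. That entry is $\varepsilon^ml_1\cdots l_m\ne0$.

Now suppose that $w\ne1$ and $\hat w\in\U_0(B(X,Q))$. Approximate a unitary path from $1$ to $\hat w$ by a polygonal path with smooth vertices and the same endpoints. After reparametrization, we obtain a smooth path $(h_t)$ of invertible elements from $1$ to $\hat w$. This path need not lie in $\G$. Choose, however, an element $v\in\F_2$ which does not commute with $w$. Since each $h_t$ normalizes $\G$,
\[
 t\longmapsto h_t\,\hat v\,h_t^{-1}\,\hat v^{-1}
\]
is a smooth path in $\G$ from $1$ to $[\hat w,\hat v]$. Theorem~\ref{thm:nu} gives $\nu([\hat w,\hat v])=1$ for every $I_0$. This contradicts the first paragraph, applied to $[w,v]\ne1$.
\end{proof}

\section{The Villadsen-type inductive system}\label{sec:system}

All our simple algebras arise from the following version of the construction in \cite{Vil99}.

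\begin{construction}\label{con:system}
The data at stage $i$ are:
\begin{itemize}
\item a connected finite complex $X_i$;
\item a Hermitian bundle $E_i\to X_i$ of rank $n_i\ge1$, represented by a projection $p_i\in C(X_i)\otimes\K$;
\item a separable, nuclear, RFD algebra $D_i$ containing $C(X_i)$ unitally.
\end{itemize}
Put $A_i=p_i(D_i\otimes\K)p_i$, and fix a dense sequence $(a_{i,l})_l$ in $A_i$. Write $\phi_{k,i}:A_k\to A_i$ for the composites of the connecting maps already defined.

Since $A_i$ is RFD, it has a unital representation $\rho_i:A_i\to M_{m_i}$ such that
\begin{equation}\label{eq:rho}
 m_i\ge i\,n_i,\qquad
 \|\rho_i\phi_{k,i}(a_{k,l})\|\ge\tfrac12\|\phi_{k,i}(a_{k,l})\|\quad(k,l\le i).
\end{equation}
By taking multiples, we may make $m_i$ as large as we wish.

After choosing $\rho_i$, we choose $X_{i+1}$ and $D_{i+1}$, a map $X_{i+1}\to X_i$, a homomorphism $D_i\to D_{i+1}$ extending the induced map $C(X_i)\to C(X_{i+1})$, and a line bundle $H_i\to X_{i+1}$. Suppressing pullbacks, set
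\[
 E_{i+1}=E_i\oplus(\C^{m_i}\otimes H_i),\qquad
 \phi_i(a)=a\oplus\bigl(\rho_i(a)\otimes1_{H_i}\bigr).
\]
The second summand of $\phi_i(a)$ belongs to $\Gamma(\End E_{i+1})\subseteq A_{i+1}$. Let $A=\varinjlim(A_i,\phi_i)$.
\end{construction}

\begin{proposition}\label{prop:system}
The algebra $A$ is simple, separable, unital, nuclear and infinite-dimensional, and it has a unique tracial state. If $K_1(D_i)=0$ for all $i$, then $K_1(A)=0$. The map induced by $\phi_i$ on $\pi_0\U$ is $[u]\mapsto[u\oplus1]$.
\end{proposition}

\begin{proof}
Separability, unitality and nuclearity pass to the limit. The projection $p_i$ is full in $C(X_i)\otimes\K$, hence in $D_i\otimes\K$. So $K_1(A_i)=K_1(D_i)$, and the assertion about $K_1$ follows. The assertion about $\pi_0\U$ holds because $U(m_i)$ is connected.

Let $J$ be a nonzero ideal of $A$. For some $k$ there is an $a\in A_k$ whose image lies in $J$ and has norm one. Choose $l$ with $\|a-a_{k,l}\|<1/4$, and take $i\ge k,l$. Then \eqref{eq:rho} gives
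\[
 \|\rho_i\phi_{k,i}(a)\|>\tfrac38-\tfrac14>0.
\]
Since $M_{m_i}\otimes1_{H_i}\subseteq A_{i+1}$, the ideal generated by $\phi_{k,i+1}(a)$ contains the projection onto $\C^{m_i}\otimes H_i$. This projection is full in $D_{i+1}\otimes\K$, hence in $A_{i+1}$. Thus $J=A$.

Each $A_i$ has a tracial state, so $A$ has one by compactness. A tracial state $\tau$ on $A_{i+1}$ restricts to one on $\Gamma(\End E_{i+1})$, and therefore assigns to a subbundle its normalized rank. For a contraction $a\in A_i$, it follows that
\[
 \Bigl|\tau(\phi_i(a))-\frac{m_i}{n_{i+1}}\operatorname{tr}\rho_i(a)\Bigr|\le\frac{n_i}{n_{i+1}}\le\frac1i.
\]
Two tracial states on $A$ thus differ by at most $2/i$ on the image of the unit ball of $A_i$, for every $i$. So they are equal. Finally, $A$ has projections of trace $n_i/n_{i+1}$. These positive numbers tend to zero, so $A$ is infinite-dimensional.
\end{proof}

\section{Passage of the obstruction to the limit}\label{sec:limit}

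\subsection{The free subgroup}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
The words $w_1=[x,y]$ and $w_2=[x^2,y]$ do not commute, so they freely generate a free subgroup of $\F_2$. As unitaries in $D(\mathrm{pt})$, they have trivial $K_1$-class. Unital $\mathcal Z$-stable algebras are $K_1$-injective \cite{Jiang}, so $w_1\otimes1$ and $w_2\otimes1$ belong to $\U_0(D(\mathrm{pt})\otimes\mathcal Z)$. By continuity of $\pi_0\U$, they belong to $\U_0(D(\mathrm{pt})\otimes W)$ for some prime dimension drop algebra $W$. Fix this $W$, and form $D(X)^\natural$ as in \eqref{eq:natural}, with $R=C(X)$. Unitary paths from $w_j\otimes1$ to $1$ are then unitaries
\[
 \tilde w_j\in D(\mathrm{pt})^\natural,\qquad \mathrm{ev}_0(\tilde w_j)=w_j\qquad(j=1,2).
\]

Apply Construction~\ref{con:system} with
\[
 X_1=\mathrm{pt},\qquad E_1=\C,\qquad X_{i+1}=X_i\times\CP^{2m_i},\qquad D_i=D(X_i)^\natural,
\]
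taking for $H_i$ the hyperplane bundle of the new factor. Lemmas~\ref{lem:natural} and~\ref{lem:D} show that the $D_i$ are separable, nuclear and RFD. They also show that $D_i$ is $KK$-equivalent to $C(X_i)$. Hence $K_1(D_i)=0$ and each $A_i$ satisfies the UCT. By Proposition~\ref{prop:system} and the permanence of the UCT under inductive limits of nuclear algebras, it remains only to find the free subgroup.

We have $E_i=\C\oplus Q_i$, where $Q_i=\bigoplus_{k<i}H_k^{\oplus m_k}$ has rank $r_i=\sum_{k<i}m_k$. Then $\dim X_i=4r_i$, and
\[
 \langle c_{r_i}(Q_i)^2,[X_i]\rangle=\prod_{k<i}\langle c_1(H_k)^{2m_k},[\CP^{2m_k}]\rangle=1.
\]
So Theorem~\ref{thm:finite} applies to $B(X_i,Q_i)$.

Evaluation at $0$ induces a unital homomorphism $A_i\to B(X_i,Q_i)$. By Proposition~\ref{prop:system}, $\phi_{1,i}(\tilde w_j)$ is homotopic to $\tilde w_j\oplus1_{Q_i}$, and this unitary is mapped to $w_j(\hat x,\hat y)$. The classes of $\phi_{1,i}(\tilde w_1)$ and $\phi_{1,i}(\tilde w_2)$ therefore satisfy no nontrivial relation in $\pi_0\U(A_i)$. This holds for every $i$, so they satisfy no nontrivial relation in $\pi_0\U(A)=\varinjlim\pi_0\U(A_i)$.
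\end{proof}

\subsection{Type I subalgebras}

We need the following result of Thom \cite[Corollary~1.2]{Thom}: for every $n$ and every $\delta>0$ there is a nontrivial $w\in\F_2$ such that $\|1-w(u,v)\|\le\delta$ for all $u,v\in U(n)$.

\begin{proposition}\label{prop:typeI}
If $S$ is a unital type~I C$^*$-algebra, then $\pi_0\U(S)$ does not contain $\F_2$.
\end{proposition}

\begin{proof}
Suppose first that $S$ is subhomogeneous. Apply Thom's result with $\delta=1$ and with $n$ a bound for the dimensions of the irreducible representations. It gives a word $w\ne1$ with $\|1-w(u,v)\|\le1$ for all $u,v\in\U(S)$. Hence $w(u,v)\in\U_0(S)$.

In general, suppose that $u,v\in\U(S)$ define an embedding of $\F_2$ in $\pi_0\U(S)$. Consider the closed ideals $J$ for which $\F_2\to\pi_0\U(S/J)$ is still injective. By continuity of $\pi_0\U$, the closure of the union of a chain of such ideals is again such an ideal. Zorn's lemma gives a maximal one. Passing to the quotient, we may assume that injectivity fails for every nonzero ideal.

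A nonzero type~I algebra contains a nonzero positive element $c$ which has rank at most one in every irreducible representation \cite[\S6.1]{Pedersen}. Let $J_0$ be the algebraic ideal generated by $c$, and let $J$ be its closure. The kernel of $\F_2\to\pi_0\U(S/J)$ is a nontrivial normal subgroup of $\F_2$, so it contains a free subgroup of rank two. Since $\U_0(S/J)$ lifts to $\U_0(S)$, two free generators of this subgroup are represented by unitaries $u_1,u_2\in1+J$.

Choose $j_1,j_2\in J_0$ with $\|u_l-(1+j_l)\|<1$ for $l=1,2$. The ranks of $j_1$ and $j_2$ are bounded uniformly over the irreducible representations of $S$. In each such representation, $C^*(j_1,j_2)$ is therefore supported on a subspace of uniformly bounded dimension. So $C^*(1,j_1,j_2)$ is subhomogeneous. It contains the polar parts of $1+j_1$ and $1+j_2$, which are homotopic to $u_1$ and $u_2$. By the first paragraph, $[u_1]$ and $[u_2]$ satisfy a nontrivial relation, a contradiction.
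\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:notASH}]
The trace on $A$ is faithful by simplicity, so $A$ is stably finite. Let $u,v\in\U(A)$ represent free generators of a copy of $\F_2$. Suppose that a type~I subalgebra $S\subseteq A$ has distance less than one from each of $u$ and $v$. Then the type~I algebra $S+\C1$ contains unitaries homotopic to $u$ and $v$ in $\U(A)$. Their classes satisfy no nontrivial relation in $\pi_0\U(S+\C1)$, contrary to Proposition~\ref{prop:typeI}. Since quotients of type~I algebras are type~I, any expression of $A$ as an inductive limit of type~I algebras would provide such an $S$.
\end{proof}

\section{Prescribed abelian groups}\label{sec:abelian}

We now use Construction~\ref{con:system} while keeping the dimension of the base at most twice the rank of the bundle. Lemma~\ref{lem:range} then allows us to compute the entire group of components.

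\subsection{The ASH case}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}(i)]
Write $G$ as an increasing union of finitely generated subgroups $G_i$. Choose finitely generated free resolutions $0\to P_i\to F_i\to G_i\to0$, and chain maps lifting the inclusions. Realize the dual map $F_i^*\to P_i^*$ by a map between wedges of $3$-spheres, and let $Y_i$ be its mapping cone. Then $\dim Y_i\le4$ and $H^4(Y_i)=G_i$. Maps between such wedges are determined up to homotopy by their effect on $H_3$. The chain maps therefore yield maps $Y_{i+1}\to Y_i$ inducing the inclusions $G_i\to G_{i+1}$.

Take $W=Z_{2,3}$, and apply Construction~\ref{con:system} with
\[
 X_1=\mathrm{pt},\qquad E_1=\C^2,\qquad X_{i+1}=X_i\times\CP^{m_i},\qquad D_i=C(Y_i\times X_i)^\natural.
\]
Here $H_i$ is the hyperplane bundle, and $\natural$ is formed relative to $C(X_i)$. We have $\dim X_i=2n_i-4$. Moreover $A_i=B_i^\natural$, formed relative to $R_i\subseteq B_i$, where
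\[
 R_i=\Gamma(X_i,\End E_i),\qquad B_i=\Gamma(Y_i\times X_i,\End E_i).
\]
By Lemma~\ref{lem:natural}, $A_i$ is subhomogeneous and $K_*(R_i)\to K_*(A_i)$ is an isomorphism. In particular $K_1(A_i)=0$. Lemma~\ref{lem:range}(i) gives $\pi_0\Phi(R_i)=0$. By naturality, the first map in \eqref{eq:exact} is zero for $A_i$. Thus
\[
 \pi_0\U(A_i)\cong\pi_0\Phi(A_i).
\]

Suppose that an algebra $T$ consists of the paths in an algebra $C$ with endpoints in subalgebras $C_0$ and $C_1$. Then $\Phi(T)$ is the homotopy pullback of $\Phi(C_0)\to\Phi(C)\leftarrow\Phi(C_1)$. So there are exact sequences
\begin{equation}\label{eq:MV}
 \pi_{j+1}\Phi(C)\to\pi_j\Phi(T)\to\pi_j\Phi(C_0)\times\pi_j\Phi(C_1)\to\pi_j\Phi(C).
\end{equation}
Since $n_i\ge2$, Lemma~\ref{lem:range}(i) gives $\pi_j\Phi(M_k(B_i))=0$ for $k\ge2$ and $j\le2$. Applying \eqref{eq:MV} to $T=B_i\otimes W$, we get $\pi_j\Phi(B_i\otimes W)=0$ for $j=0,1$. The same holds for $R_i\otimes W$. Now apply \eqref{eq:MV} to $T=A_i$. It shows that $\mathrm{ev}_0$ induces an isomorphism
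\[
 \pi_0\Phi(A_i)\cong\pi_0\Phi(B_i)\cong H^{2n_i}(Y_i\times X_i)\cong G_i.
\]

These identifications are natural for the corner maps $a\mapsto a\oplus0$. By Lemma~\ref{lem:range}(ii), the corner map induces pullback followed by multiplication by $c_1(H_i)^{m_i}$. This is the inclusion $G_i\to G_{i+1}$. By Proposition~\ref{prop:system}, $\phi_i$ induces the same map on $\pi_0\U$. Hence $\pi_0\U(A)\cong G$, and the other assertions also follow from that proposition.
\end{proof}

\subsection{The AH case}

Let $G$ be a finite abelian group, and let $E\to X$ be a bundle of rank $n\geq2$. We say that $(X,E)$ \emph{carries} $G$ if:
\begin{enumerate}
\item[(a)] $X$ is a simply connected finite complex with $\dim X\le2n$ and $H^{\mathrm{odd}}(X)=0$;
\item[(b)] $H^{2n}(X)$ is identified with $G$;
\item[(c)] $c_{n-j}(E)s_j(\xi)=0$ for all $0\le j\le n$ and all $\xi\in K^0(X)$.
\end{enumerate}
In this situation $K^1(X)=0$. Lemma~\ref{lem:range} and \eqref{eq:exact} then give $\pi_0\U(\Gamma(\End E))\cong G$.

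\begin{lemma}\label{lem:carry}
Suppose that $(X,E)$ carries $G$, and let $n$ be the rank of $E$.
\begin{enumerate}
\item[(i)] Let $H$ be the hyperplane bundle on $\CP^m$. Then $(X\times\CP^m,E\oplus H^{\oplus m})$ carries $G$, with the identification given by multiplication by $c_1(H)^m$.
\item[(ii)] Let $G\subseteq G'$, where $G'$ is a finite abelian group with $n!\,G'=0$. Then there is a map $f:X'\to X$ such that $(X',f^*E)$ carries $G'$ and $f^*:H^{2n}(X)\to H^{2n}(X')$ is the inclusion.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Conditions (a) and (b) follow from the K\"unneth formula. Put $h=c_1(H)$. The group $K^0(X\times\CP^m)$ is generated by the classes $\xi\otimes H^l$, and
\[
 s_j(\xi\otimes H^l)=\sum_a\binom ja s_a(\xi)(lh)^{j-a}.
\]
Each class in (c) for the product is therefore an integer combination of terms
\[
 c_b(E)\,s_a(\xi)\,h^{n+m-a-b}.
\]
Such a term vanishes for dimension reasons unless $a+b=n$. In that case it vanishes by (c) for $(X,E)$.

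(ii) Write $G^\vee=\operatorname{Ext}(G,\Z)$. By (a), (b) and the universal coefficient theorem, $H_{2n}(X)=0$ and $H_{2n-1}(X)=G^\vee$. We use the homology decomposition of a simply connected complex \cite[Theorem~4H.3]{Hatcher}. It shows that $X$ is homotopy equivalent to the mapping cone of a cellular map
\[
 k:M(G^\vee,2n-2)\longrightarrow X_0
\]
which is zero on reduced homology. Here $M$ denotes a Moore space, and $X_0$ is a simply connected finite complex of dimension at most $2n-1$ with no homology above degree $2n-2$.

Realize $(G')^\vee\to G^\vee$ by a cellular map of Moore spaces, and let $X'$ be the mapping cone of its composite with $k$. The induced map $f:X'\to X$ is an isomorphism on homology through degree $2n-2$, and is $(G')^\vee\to G^\vee$ in degree $2n-1$. Thus $f^*$ is an isomorphism below degree $2n$ and is the inclusion $G\to G'$ in degree $2n$. This gives (a) and (b).

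Both Atiyah--Hirzebruch spectral sequences collapse, since the cohomology is concentrated in even degrees. Consequently $K^0(X')$ is generated by $f^*K^0(X)$ together with the classes which vanish on the $(2n-1)$-skeleton. Condition (c) holds for the former by naturality. A class $\xi$ of the latter kind is pulled back from the reduced $K$-theory of a wedge of $2n$-spheres. So $s_j(\xi)=0$ for $j<n$, and Bott integrality gives $s_n(\xi)\in n!\,H^{2n}(X')=0$.
\end{proof}

The next fact also follows from the rational calculations in \cite{KSS}.

\begin{lemma}\label{lem:torsion}
If $A$ is a unital AH algebra, then $\ker\kappa_A$ is a torsion group.
\end{lemma}

\begin{proof}
Compact metrizable spaces are inverse limits of finite complexes. By continuity, we may therefore assume that $A=\Gamma(\End E)$, where $E$ has rank $n$ over a connected finite complex $X$. Then
\[
 \pi_0\U(A)\cong\pi_1\bigl(\operatorname{Map}(X,BU(n)),E\bigr),
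\]
compatibly with the addition of trivial summands \cite{Gottlieb}. The Chern classes define a rationalization $c:BU(n)\to\prod_{j\le n}K(\mathbb Q,2j)$. Since $X$ is finite, each component of the mapping space is nilpotent, and composition with $c$ rationalizes it \cite[Chapter~II]{HMR}. The kernel of the induced map on $\pi_1$ is therefore torsion. But $c$ factors through $BU(n+k)$ for every $k$, so this kernel contains $\ker\kappa_A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}(ii)]
Necessity is Lemma~\ref{lem:torsion}. Conversely, write the torsion group $G$ as an increasing union of finite subgroups $G_i$, with $G_1=0$. We apply Construction~\ref{con:system} with $D_i=C(X_i)$. Start with $(X_1,E_1)=(\mathrm{pt},\C^2)$, which carries $G_1$.

Suppose that $(X_i,E_i)$ carries $G_i$. Choose $\rho_i$ with $m_i\ge|G_{i+1}|$. Apply Lemma~\ref{lem:carry}(i) with $m=m_i$, and then Lemma~\ref{lem:carry}(ii) with $G'=G_{i+1}$. This gives a map $X_{i+1}\to X_i\times\CP^{m_i}$. If $H_i$ is the pullback of the hyperplane bundle, then $(X_{i+1},E_{i+1})$ carries $G_{i+1}$.

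Thus $K_1(A_i)=0$ and $\pi_0\U(A_i)\cong G_i$ for all $i$. By Lemma~\ref{lem:range}(ii) and Proposition~\ref{prop:system}, the connecting maps induce the inclusions. So $A$ is an AH algebra with the properties listed in Theorem~\ref{thm:abelian}(i).

Finally, Nistor's formula \cite{Nistor} gives
\[
 \operatorname{sr}(A_i)=\Bigl\lceil\frac{\lfloor\dim X_i/2\rfloor}{n_i}\Bigr\rceil+1\le2,
\]
and this bound passes to the inductive limit.
\end{proof}

\section{Further perspective}

\subsection{Two consequences}

Theorem~\ref{thm:finite}, with $X$ a point, shows that the canonical map $\F_2\to\pi_0\U(C^*(\F_2))$ is injective, where $C^*(\F_2)$ is the full group C$^*$-algebra.

For the algebra $A$ of Theorem~\ref{thm:free}, the group $\U(A)$ has a nonamenable discrete quotient. Hence $\U(A)$ is not amenable in the norm topology, although $A$ is simple, nuclear and monotracial. This should be compared with a conjecture of Alekseev, Schmidt and Thom, which relates such amenability to nuclearity and the existence of traces on quotients.

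\subsection{What is not determined}

In Theorem~\ref{thm:free} we exhibit a free subgroup but do not compute the whole group $\pi_0\U(A)$. We do not know which nonabelian countable groups occur for simple algebras. Nor do we decide whether this example has locally finite nuclear dimension, a weaker approximation property which is also discussed in \cite{EHSSTW}.

\begin{thebibliography}{99}

\bibitem{Bott} R. Bott, \emph{A note on the Samelson product in the classical groups}, Comment. Math. Helv. 34 (1960).

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Amer. Math. Soc., 2008.

\bibitem{Chen} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem{Cuntz} J. Cuntz, \emph{$K$-theory for certain C$^*$-algebras}, Ann. of Math. 113 (1981).

\bibitem{Dwyer} W. G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl. Algebra 6 (1975).

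\bibitem{EHSSTW} S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis and S. White, \emph{Regular simple nuclear C$^*$-algebras}, arXiv:2610.09390.

\bibitem{GK} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. 639 (2010).

\bibitem{Gottlieb} D. H. Gottlieb, \emph{Applications of bundle map theory}, Trans. Amer. Math. Soc. 171 (1972).

\bibitem{HK} H. Hamanaka and A. Kono, \emph{On $[X,U(n)]$ when $\dim X$ is $2n$}, J. Math. Kyoto Univ. 43 (2003).

\bibitem{Hatcher} A. Hatcher, \emph{Algebraic topology}, Cambridge Univ. Press, 2002.

\bibitem{HMR} P. Hilton, G. Mislin and J. Roitberg, \emph{Localization of nilpotent groups and spaces}, North-Holland, 1975.

\bibitem{Jiang} X. Jiang, \emph{Nonstable $K$-theory for $\mathcal Z$-stable C$^*$-algebras}, arXiv:math/9707228.

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless C$^*$-algebra}, Amer. J. Math. 121 (1999).

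\bibitem{KSS} J. R. Klein, C. L. Schochet and S. B. Smith, \emph{Continuous trace C$^*$-algebras, gauge groups and rationalization}, J. Topol. Anal. 1 (2009).

\bibitem{Magnus} W. Magnus, \emph{Beziehungen zwischen Gruppen und Idealen in einem speziellen Ring}, Math. Ann. 111 (1935).

\bibitem{Nistor} V. Nistor, \emph{Stable rank for a certain class of type I C$^*$-algebras}, J. Operator Theory 17 (1987).

\bibitem{Pedersen} G. K. Pedersen, \emph{C$^*$-algebras and their automorphism groups}, Academic Press, 1979.

\bibitem{RRT} A. G. Ravnanger, M. R{\o}rdam and R. Toyota, \emph{Proper infiniteness does not imply $K_1$-injectivity}, arXiv:2612.11305.

\bibitem{Rieffel} M. A. Rieffel, \emph{The homotopy groups of the unitary groups of non-commutative tori}, J. Operator Theory 17 (1987).

\bibitem{RLL} M. R{\o}rdam, F. Larsen and N. J. Laustsen, \emph{An introduction to $K$-theory for C$^*$-algebras}, Cambridge Univ. Press, 2000.

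\bibitem{Steenrod} N. Steenrod, \emph{The topology of fibre bundles}, Princeton Univ. Press, 1951.

\bibitem{Thom} A. Thom, \emph{Convergent sequences in discrete groups}, Canad. Math. Bull. 56 (2013); arXiv:1003.4093.

\bibitem{Toms11} A. S. Toms, \emph{$K$-theoretic rigidity and slow dimension growth}, Invent. Math. 183 (2011); arXiv:0910.2061.

\bibitem{Toms26} A. S. Toms, \emph{A simple C$^*$-algebra which is not $K_1$-injective}, arXiv:2609.09535.

\bibitem{Vil99} J. Villadsen, \emph{On the stable rank of simple C$^*$-algebras}, J. Amer. Math. Soc. 12 (1999).

\bibitem{Vil02} J. Villadsen, \emph{Comparison of projections and unitary elements in simple C$^*$-algebras}, J. Reine Angew. Math. 549 (2002).

\bibitem{Yuen} Y. Yuen, \emph{Groups of invertible elements of Banach algebras}, Bull. Amer. Math. Soc. 79 (1973).

\end{thebibliography}

\end{document}
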